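\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremNN}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\def\pf{\noindent{\textit{Proof.} }}
\def\qed{\hfill{q.e.d.}\medskip}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Ch}{{\mathcal Ch}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Hy}{{\mathbb H}}

\begin{document}

\title[Cheeger constant and fundamental group]{The Cheeger constant of a manifold with Ricci curvature bounded from below and the growth of its fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a complete $(n+1)$-dimensional Riemannian manifold with $n\ge 2$ and $\Ric_g\ge -ng$, so that its Cheeger constant is at most $n$. We prove that, when this constant equals $n$, either $M$ is a warped product cusp or the orbits of its fundamental group grow, in each shell of radius $R$ and unit width, at most like $e^{(n-2)R/2}$. Nothing is assumed about $M$ at infinity. This extends the estimate of Schoen and Yau for limit sets of Kleinian groups to variable curvature. In particular, a Poincar\'e-Einstein manifold whose conformal infinity has non-negative Yamabe invariant has critical exponent at most $\frac{n-2}{2}$, and for $n\ge3$ equality forces it to be hyperbolic. We also determine all complete hyperbolic manifolds with Cheeger constant $n$, and the homotopy types that occur in dimension three.
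\end{abstract}


\maketitle

\section{Introduction}

On a convex cocompact hyperbolic manifold $M=\Hy^{n+1}/\Gamma$, one number governs both the spectrum and the conformal geometry at infinity. It is the critical exponent $\delta$ of $\Gamma$, which is also the Hausdorff dimension of the limit set. D. Sullivan \cite{Su} showed that the bottom $\lambda_0(M)$ of the spectrum is $\frac{n^2}{4}$ if $\delta\le\frac n2$, and $\delta(n-\delta)$ otherwise. R. Schoen and S.-T. Yau \cite{SY} proved that $\delta\le\frac{n-2}{2}$ when the Yamabe invariant $\Y(\partial M,[\gamma])$ of the conformal infinity is non-negative. S. Nayatani \cite{N} proved that, for $n\ge3$, this invariant has the sign of $\frac{n-2}{2}-\delta$.

Part of this picture has been recovered for Poincar\'e-Einstein (PE) manifolds. J. Lee \cite{L} proved that $\Y(\partial M,[\gamma])\ge0$ implies $\lambda_0(M)=\frac{n^2}{4}$. C. Guillarmou and J. Qing \cite{GQ} characterized positive Yamabe type by the position of the first scattering pole. O. Hijazi, S. Montiel and S. Raulot \cite{HMR} considered conformally compact manifolds of order $C^{m,\alpha}$, $m\geq3$, with
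\begin{equation}\label{ALH}
\Ric_g+ng\ge0,\qquad R_g+n(n+1)=o(r^2),
\end{equation}
where $r$ is a defining function. For these asymptotically locally hyperbolic (ALH) manifolds, they showed that $\Y(\partial M,[\gamma])\ge0$ if and only if the Cheeger constant $\Ch(M,g)$ takes its largest possible value $n$. We refer to \cite{PA,Wu} for recent work in this direction.

The group plays no role in these statements. However, the fundamental group $\Gamma$ of any complete manifold acts on the universal cover $X$. Given $p\in X$, it has a counting function and a {\em critical exponent}
$$
N(R)=\#\{\sigma\in\Gamma\,:\,d(p,\sigma p)\le R\},\qquad
\delta=\limsup_{R\to\infty}\frac{\log N(R)}{R}.
$$
When $\Ric_g\ge-ng$, volume comparison gives $\delta\le n$. The theorems of E. Witten and S.-T. Yau \cite{WY}, M. Cai and G. Galloway \cite{CG}, and P. Li and J. Wang \cite{LW} restrict the ends of $M$ and of its covers, but do not address this growth. To our knowledge, the bound $\frac{n-2}{2}$ has been available only in conformally flat geometry (see \cite{De} for recent applications).

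We show that this bound follows from Ricci curvature and isoperimetry alone, and that no conformal boundary is needed. Let us call $M$ a {\em cusp} if it is isometric to $(\R\times P,dt^2+e^{2t}g_P)$, where $(P,g_P)$ is complete but not necessarily compact. Our main result (see Theorems \ref{equivalence} and \ref{main}) is the following.

\begin{theoremNN}
Let $(M,g)$ be a complete $(n+1)$-dimensional Riemannian manifold with $n\ge2$ and
$$
\Ric_g+ng\ge0,\qquad \Ch(M,g)=n.
$$
If $M$ is not a cusp, there is a constant $C$ such that
$$
N(R+1)-N(R)\le C\,e^{\frac{n-2}{2}R}\qquad\text{for all }R\ge0.
$$
In particular, $\delta\le\frac{n-2}{2}$.
\end{theoremNN}

The bound can be attained, and cusps have to be excluded (see Section \ref{Examples}). For ALH manifolds, we obtain both classical relations as inequalities whose equality cases single out the hyperbolic metrics (see Theorem \ref{rigidity}).

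\begin{theoremNN}
Let $(M,g)$ be an $(n+1)$-dimensional conformally compact manifold of order $C^{m,\alpha}$, $m\ge3$, $0<\alpha<1$, satisfying \eqref{ALH}.
\begin{enumerate}
\item If $n\ge3$ and $\Y(\partial M,[\gamma])\ge0$, then $\delta\le\frac{n-2}{2}$. Equality holds if and only if $M$ is hyperbolic and $\Y(\partial M,[\gamma])=0$.
\item If $\delta\ge\frac n2$, then $\lambda_0(M)\le\delta(n-\delta)$. Equality holds if and only if $M$ is hyperbolic.
\end{enumerate}
\end{theoremNN}

The inequality in (2) can also be obtained by comparing Green functions, and the point there is the equality case. It is an infinite volume counterpart of the entropy rigidity theorem of F. Ledrappier and X. Wang \cite{LeW}.

The proof of the main result has two steps. We first show that $\Ch(M,g)=n$ is equivalent to the existence of a function $f$ with $|\nabla f|=1$ and $\Delta f\ge n$. This function replaces the boundary metric of non-negative scalar curvature. It is built by minimizing the brane action of \cite{WY}, a functional also used by X. Wang \cite{W} to reprove Lee's theorem. We then compare $f$ with the distance $d$ from a point of $X$. The gradients of $d+f$ and $d-f$ are orthogonal, and this yields an energy estimate for $d-f$ whose only source term is $\coth d-1\sim 2e^{-2d}$. That factor accounts for the shift from $\frac n2$ to $\frac{n-2}{2}$.

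In the equality cases we look for a horofunction with maximal Laplacian, as in \cite{LW,LeW,Liu}. We also use the boundary values of distance functions, an idea of S. Dutta and M. Javaheri \cite{DJ} and of G. Li, J. Qing and Y. Shi \cite{LQS}.

Among the consequences, we determine which complete hyperbolic manifolds have Cheeger constant $n$, with no finiteness hypothesis (Corollary \ref{kleinian}). We also show that a three-manifold with $\Ric_g\ge-2g$ and Cheeger constant $2$ is a cusp, or is homotopy equivalent to a point or a circle (Corollary \ref{three}).

\section{Manifolds with Ricci curvature bounded from below}

From now on, $(M,g)$ is complete and connected, has dimension $n+1\ge3$, and satisfies $\Ric_g\ge-ng$. We write $d=d(p,\cdot)$ on $X$, and $d_F$ for the distance to a closed set $F$. We put
$$
\tau_0=\frac{n-2}{2}.
$$
For locally Lipschitz functions, statements about gradients hold almost everywhere, and those about Laplacians hold in the sense of distributions. The mean curvature of the boundary of a domain is the divergence of its outer unit normal. The letters $C$ and $c$ denote constants that may change from line to line.

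The Cheeger constant is the infimum of $A(\partial\Omega)/V(\Omega)$ over the smooth compact domains $\Omega\subset M$. By the coarea formula, it is the largest constant such that
\begin{equation}\label{L1}
\Ch(M,g)\int_M\chi\le\int_M|\nabla\chi|
\end{equation}
for all compactly supported Lipschitz functions $\chi\ge0$. Applying this to functions of the distance to a point and using Bishop's inequality, one gets $\Ch(M,g)\le n$.

We will use the comparison $\Delta d\le n\coth d$ and its version for hypersurfaces \cite{HK}. Suppose that, near each of its points which is nearest to some exterior point, the closed set $F$ is a $C^2$ domain with mean curvature at most $nh$. Then, outside $F$,
\begin{equation}\label{comparison}
\Delta d_F\le n\tanh(d_F+c)\ \text{ if }h=\tanh c,\qquad \Delta d_F\le-n\ \text{ if }h=-1.
\end{equation}
If the non-empty closed sets $F_j$ leave every compact set, a subsequence of the functions $d_{F_j}$, normalized by additive constants, converges locally uniformly. The limit decreases with unit speed along some ray from each point, so its gradient has norm one. When the $F_j$ are points, the limit $b$ is called a {\em horofunction}, and it satisfies $\Delta b\le n$.

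The next lemma collects some standard splitting arguments.

\begin{lemma}\label{splitting}
If $M$ carries a function $b$ with $|\nabla b|=1$ and $\Delta b=n$, then $M$ is a cusp. If $X$ carries such a function, then $M$ is a cusp or is hyperbolic.
\end{lemma}

\pf
The function $b$ is smooth, and Bochner's formula gives
$$
0=|\nabla^2b|^2+\Ric_g(\nabla b,\nabla b)\ge\frac{(\Delta b)^2}{n}-n=0.
$$
So $\nabla^2b=g-db^2$, and the flow of $\nabla b$ gives the warped product with $t=b$.

Suppose now that $b$ is defined on $X=\R\times P$. If it is $\Gamma$-invariant, $M$ is a cusp. If $b\circ\sigma-b$ is a non-zero constant for some $\sigma\in\Gamma$, then $\sigma$ or its inverse induces a contracting homothety of $P$. Its iterates converge to a fixed point, and the scaling of curvature forces $P$ to be flat. Thus $M$ is hyperbolic.

In the remaining case, some $b\circ\sigma-b$ is not constant. The functions $u_1=e^b$ and $u_2=e^{b\circ\sigma}$ solve $\nabla^2u=ug$. Hence $u_1u_2-\langle\nabla u_1,\nabla u_2\rangle$ is a constant $c$, and $c>0$ because $\nabla b\not\equiv\nabla(b\circ\sigma)$. The sum $u=u_1+u_2$ satisfies $u^2-|\nabla u|^2=2c$. Along a geodesic issuing in the direction $-\nabla u$, it reaches the value $\sqrt{2c}$, so it has a critical point. A complete manifold carrying a positive solution of $\nabla^2u=ug$ with a critical point is the hyperbolic space \cite{K}.
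\qed

For $s\ge0$, an {\em $s$-potential} on $M$ is a locally Lipschitz function $f$ such that
\begin{equation}\label{potential}
w:=1-|\nabla f|^2\ge0\qquad\text{and}\qquad \Delta f\ge n-sw .
\end{equation}
When $s>0$, this says that $v=e^{-sf}$ satisfies
\begin{equation}\label{super}
|\nabla v|\le sv\qquad\text{and}\qquad\Delta v+s(n-s)v\le0 .
\end{equation}
An $s$-potential is an $s'$-potential for each $s'\ge s$, and the constants are $n$-potentials. So we may define
$$
\tau=\tau(M)=\inf\{s\ge\tau_0\,:\,M\text{ carries an $s$-potential}\}\in[\tau_0,n].
$$

\begin{proposition}\label{spectrum}
The manifold $M$ carries a $\tau$-potential. Moreover, $\lambda_0(M)=\frac{n^2}{4}$ if $\tau\le\frac n2$, and $\lambda_0(M)=\tau(n-\tau)$ if $\tau\ge\frac n2$.
\end{proposition}

\pf
Potentials are $1$-Lipschitz and can be normalized at a point. The inequality $\Delta f\ge n-s+s|\nabla f|^2$ passes to locally uniform limits, by weak lower semicontinuity of the last term. So the infimum is attained.

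Let $s=\max(\tau,\frac n2)$. The positive supersolution \eqref{super} gives $\lambda_0(M)\ge s(n-s)$. By Cheng's inequality \cite{Cg}, we can write $\lambda_0(M)=s'(n-s')$ with $\frac n2\le s'\le n$, and then $s'\le s$. There is a positive solution of $\Delta v+\lambda_0(M)v=0$ \cite{Su}. The sharp gradient estimate of \cite{LW} (see also \cite{SW}) states that any such solution satisfies $|\nabla v|\le s'v$. Thus $\tau\le s'$, and $s=s'$.
\qed

We end this section with the pointwise inequality on which the paper rests. Let $f$ be an $s$-potential and $D$ the distance to a compact set $E$. Put
$$
a=D+f,\qquad\psi=D-f,\qquad\chi=\eta(a)\,\zeta(\psi)\,e^{-sa}.
$$
Here $\eta$ and $\zeta$ are $C^1$ functions from $\R$ to $[0,1]$ which vanish near $+\infty$, so $\chi$ has compact support. We call the pair $(\eta,\zeta)$ {\em admissible} if $\zeta$ is non-increasing, and either $\eta$ is non-increasing or $w\equiv0$. Outside $E$ we have $\langle\nabla a,\nabla\psi\rangle=w$. So, for an admissible pair,
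\begin{equation}\label{key}
-\langle\nabla\chi,\nabla\psi\rangle\ \ge\ s\chi w+\eta(a)\,|\zeta'(\psi)|\,e^{-sa}|\nabla\psi|^2 .
\end{equation}
The term $s\chi w$ will cancel the one allowed in \eqref{potential}.

\section{Manifolds with maximal Cheeger constant}

In this section, we find a substitute for the condition $\Y(\partial M,[\gamma])\ge0$ which makes sense on every complete manifold. We say that a compact set $E\subset M$ is {\em trapped} if it has non-empty interior and, for some $c\in\R$,
$$
\Delta d_E\le n\tanh(d_E+c)\qquad\text{on }M\setminus E.
$$
By \eqref{comparison}, a smooth compact domain with mean curvature less than $n$ is trapped.

\begin{lemma}\label{notrapped}
If $\Ch(M,g)=n$, or if $M$ carries a $\tau_0$-potential, then $M$ is non-compact and contains no trapped set.
\end{lemma}

\pf
A closed manifold has Cheeger constant zero and no function with $\Delta f\ge n-\tau_0>0$, so $M$ is non-compact. Suppose that $E$ is trapped, and put $D=d_E$.

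Assume first that $\Ch(M,g)=n$. Let $V(\rho)$ be the volume of $\{D\le\rho\}$, and let $A=V'$. Inequality \eqref{L1} gives $A\ge nV$, and so $V(\rho)\ge V(0)e^{n\rho}$. Testing the inequality for $\Delta D$ with functions of $D$ gives $A'\le n\tanh(\rho+c)A$ in the sense of distributions on $(0,\infty)$. Therefore
$$
(A-nV)'\le-n\big(1-\tanh(\rho+c)\big)A\le-c'e^{(n-2)\rho}
$$
for some $c'>0$. Since $n\ge2$, the function $A-nV$ eventually becomes negative, which is a contradiction.

Assume now that $f$ is a $\tau_0$-potential. Outside $E$, we have
$$
\Delta\psi\le-c'e^{-2D}+\tau_0w .
$$
Let $\theta$ be a Lipschitz function of $D$ with values in $[0,1]$, equal to $0$ for $D\le\frac12$ and to $1$ for $D\ge1$. Testing with $\theta\chi$ and using \eqref{key} with $s=\tau_0$, we obtain
$$
c'\int_M\theta\chi e^{-2D}\le\int_M\chi|\nabla\theta||\nabla\psi|\le C,
$$
where $C$ does not depend on the admissible pair. Let $\eta$ and $\zeta$ increase to $1$. Since $\tau_0+2=n-\tau_0$, this shows that $v=e^{-(n-\tau_0)D-\tau_0f}$ is integrable. On the other hand, \eqref{potential} gives, on all of $M$,
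$$
\dv(v\nabla f)=v\big(\Delta f-\tau_0|\nabla f|^2-(n-\tau_0)\langle\nabla D,\nabla f\rangle\big)\ge(n-\tau_0)\,v\,(1-|\nabla D|).
$$
The right side is non-negative, and it is positive in the interior of $E$. Testing with $1-\theta(D/k)$ yields $\int_{{\rm int}\,E}v\le\frac Ck\int_Mv$ for all $k\ge1$. This is again a contradiction.
\qed

Given a smooth function $h$, let $\mathcal A_h(\Omega)={\rm Per}(\Omega)-\int_\Omega h$. A set of locally finite perimeter is an {\em $h$-minimizer} if it minimizes $\mathcal A_h$ under compactly supported modifications. We choose the open representative whose boundary is the support of the perimeter measure. We need two facts from the regularity theory of almost minimal boundaries (see \cite[Part III]{Mag} and \cite{Mo}).
\begin{enumerate}
\item[(R1)] If a small geodesic ball touches $\partial\Omega$ from one side at $y$, then near $y$ the boundary is smooth and has mean curvature $h$. Indeed, the tangent cone at $y$ lies in a half-space, so it is a hyperplane.
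\item[(R2)] If $h_j\to h$ smoothly on compact sets, a sequence of $h_j$-minimizers $\Omega_j$ subconverges in $L^1_{\rm loc}$ to an $h$-minimizer $\Omega$. Every limit of points of the $\partial\Omega_j$ belongs to $\partial\Omega$.
\end{enumerate}

\begin{proposition}\label{barriers}
Suppose that $M$ is non-compact and contains no trapped set. For each smooth compact domain $B\subset M$, there is a non-empty closed set $F$, disjoint from the interior of $B$, such that
$$
\Delta d_{F}\le-n\qquad\text{on }M\setminus F .
$$
The same inequality holds for every non-empty subset of $F$ which is open and closed in $F$.
\end{proposition}

\pf
Let $Z$ be a compactly supported vector field with $|Z|\le1$ which equals the outer unit normal along $\partial B$. By the divergence theorem, every bounded set $\Omega$ of finite perimeter satisfies
\begin{equation}\label{cut}
\begin{aligned}
{\rm Per}(\Omega\cup B)&\le {\rm Per}(\Omega)+\int_{B\setminus\Omega}\dv Z,\\
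{\rm Per}(\Omega\cap B)&\le {\rm Per}(\Omega)-\int_{\Omega\setminus B}\dv Z .
\end{aligned}
\end{equation}
Choose a smooth function $h_0\ge0$, with compact support $K$, such that $h_0>|\dv Z|$ on $B$. Let $(B_j)$ be an exhaustion by smooth compact domains with $K\subset B_1$ and $B_{j-1}\subset{\rm int}\,B_j$. Let $Z_j$ be associated with $B_j$ as $Z$ is with $B$. For $j\ge2$, set
$$
h_j=n-\frac1j+h_0-k_j,
$$
where $k_j\ge0$ is smooth, vanishes on $B_{j-1}$, and exceeds $n+|\dv Z_j|$ outside $B_j$.

Let $\Omega_j$ minimize $\mathcal A_{h_j}$ among the subsets of $B_j$. By the second inequality in \eqref{cut} for $B_j$, it minimizes among all bounded sets. By the first inequality for $B$, it contains the interior of $B$.

We claim that $\partial\Omega_j$ meets $K$. Otherwise $h_j\le n-\frac1j$ on $\partial\Omega_j$. Then (R1) and \eqref{comparison} would show that $\overline{\Omega_j}$ is trapped.

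By (R2), the $\Omega_j$ subconverge to an $(n+h_0)$-minimizer $\Omega$. It contains the interior of $B$, and its boundary meets $K$. So $F=M\setminus\Omega$ is non-empty. At the points covered by (R1), the mean curvature of $F$ is $-n-h_0\le-n$. We conclude by \eqref{comparison}, which applies equally to the open and closed subsets of $F$.
\qed

\begin{theorem}\label{equivalence}
Let $(M,g)$ be a complete $(n+1)$-dimensional manifold with $n\ge2$ and $\Ric_g+ng\ge0$. The following conditions are equivalent:
\begin{enumerate}
\item $\Ch(M,g)=n$;
\item $\tau(M)=\frac{n-2}{2}$;
\item there is a function $f$ on $M$ with $|\nabla f|=1$ and $\Delta f\ge n$.
\end{enumerate}
\end{theorem}

\pf
If (1) or (2) holds, Lemma \ref{notrapped} and Proposition \ref{barriers} provide closed sets $F_j$ leaving every compact set, with $\Delta d_{F_j}\le-n$. A limit of the normalized functions $-d_{F_j}$ satisfies (3).

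Conversely, a function as in (3) is a $0$-potential, which gives (2). It also gives
$$
n\int\chi\le-\int\langle\nabla f,\nabla\chi\rangle\le\int|\nabla\chi|
$$
for every test function $\chi\ge0$, and hence (1). This last step is the argument of G. Carron used in \cite{FR,HMR}.
\qed

\section{Some examples}\label{Examples}

\begin{example}\label{cusps}
On a cusp, $f=t$ satisfies $|\nabla f|=1$ and $\Delta f=n$. So $\Ch(M,g)=n$ and $\tau=\tau_0$. Take $P=\R^n/\mathbb Z^k$. Then $d(p,\sigma p)=2\log|\sigma|+O(1)$ for $\sigma\in\mathbb Z^k\setminus\{0\}$, and $\delta=\frac k2$. This exceeds $\tau_0$ when $k=n-1$ or $k=n$.

A conformally compact cusp is the hyperbolic space. Indeed, letting $t\to-\infty$, we see that bounded curvature forces $P$ to be flat, and that a lower bound on the injectivity radius forces it to be simply connected.
\end{example}

\begin{example}\label{hyperbolic}
Let $M=\Hy^{n+1}/\Gamma$ be any complete hyperbolic manifold. The function $\phi=\log\cosh d$ satisfies $|\nabla\phi|\le1$ and $\Delta\phi=n+1-|\nabla\phi|^2\ge n$. So $e^{-s\phi}$ satisfies \eqref{super} for every $s>0$. If $s>\delta$, the series $\sum_{\sigma\in\Gamma}e^{-s\phi\circ\sigma}$ converges, descends to $M$, and also satisfies \eqref{super}. Therefore
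$$
\tau(M)\le\max(\delta,\tau_0).
$$

Now let $n=2k$, and let $\Gamma$ be a torsion-free cocompact lattice of a totally geodesic $\Hy^k\subset\Hy^{n+1}$. Then $\delta=k-1=\tau_0$, so $\Ch(M,g)=n$ by Theorem \ref{equivalence}. The function $N(R)$ is comparable to $e^{\tau_0R}$ if $k\ge2$, and to $R$ if $k=1$. These manifolds attain the bound of the next section.
\end{example}

\section{The Cheeger constant of $(M,g)$ and the growth of its fundamental group}

We now work on the universal cover. Given an $s$-potential $f$ on $M$, we lift it to $X$ and normalize it by $f(p)=0$. Then $|f|\le d$, and $f$ vanishes on the orbit of $p$. We use the notation of \eqref{key} with $D=d$, and we introduce the non-negative measure
$$
\nu=n\coth d-\Delta d .
$$
Since $\Delta\psi\le n(\coth d-1)+sw-\nu$, inequality \eqref{key} gives, for every admissible pair,
\begin{equation}\label{energy}
\int_X\chi\,d\nu+\int_X\eta(a)|\zeta'(\psi)|e^{-sa}|\nabla\psi|^2\le n\int_X\chi\,(\coth d-1).
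\end{equation}
The first of the following lemmas controls the right side from above. The second controls the left side from below.

\begin{lemma}\label{shell}
Let $f$ be an $s$-potential. If $\kappa>\beta\ge s$ and $\kappa+\beta\ge n$, then
$$
\sup_{R\ge0}\int_{\{R\le d\le R+1\}}e^{-\kappa d-\beta f}<\infty .
$$
\end{lemma}

\pf
Put $v=e^{-\kappa d-\beta f}$ and $Z=v\,(\kappa\nabla d-\beta\nabla f)$. Then
\begin{align*}
\dv Z&=v\big(\kappa\Delta d-\beta\Delta f-\kappa^2+\beta^2(1-w)\big)\\
&\le v\big(\kappa n(\coth d-1)+(\kappa-\beta)(n-\kappa-\beta)+\beta(s-\beta)w\big)\\
&\le\kappa n(\coth d-1)\,v .
\end{align*}
The flux $\Phi(R)=\int_{\{d=R\}}\langle Z,\nabla d\rangle$ is defined for almost every $R$, and it is at least $(\kappa-\beta)\int_{\{d=R\}}v$. Testing with functions of $d$, we get
$$
\Phi'\le\frac{\kappa n}{\kappa-\beta}(\coth R-1)\,\Phi
$$
in the sense of distributions on $(0,\infty)$. As $\coth R-1$ is integrable at infinity, $\Phi$ is essentially bounded on $[1,\infty)$. The coarea formula finishes the proof.
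\qed

\begin{lemma}\label{gap}
Let $f$ be an $s$-potential. If $M$ is not a cusp, there are $\rho,c>0$ such that
$$
\int_{B_\rho(\sigma p)}|\nabla\psi|^2\ge c\qquad\text{whenever $\sigma\in\Gamma$ and }d(p,\sigma p)\ge\rho .
$$
\end{lemma}

\pf
Suppose not. Since $f$ is invariant, there are points $q_j$ of the orbit with $d(p,q_j)\ge j$ and
$$
\int_{B_j(p)}|\nabla d_{q_j}-\nabla f|^2\le\frac1j.
$$
Then $|\nabla f|=1$, and so $\Delta f\ge n$. Passing to the limit in $\Delta d_{q_j}\le n\coth d_{q_j}$ gives $\Delta f\le n$. As $f$ is defined on $M$, Lemma \ref{splitting} shows that $M$ is a cusp.
\qed

Together with Theorem \ref{equivalence}, the following result contains the first theorem of the Introduction.

\begin{theorem}\label{main}
Let $(M,g)$ be a complete $(n+1)$-dimensional manifold with $n\ge2$ and $\Ric_g+ng\ge0$, and let $\tau=\tau(M)$.
\begin{enumerate}
\item If $M$ is not a cusp, then $N(R+1)-N(R)\le Ce^{\tau R}$ for all $R\ge0$. In particular, $\delta\le\tau$.
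\item If $\tau>\frac{n-2}{2}$ and $\sum_{\sigma\in\Gamma}e^{-\tau d(p,\sigma p)}=\infty$, then $M$ is hyperbolic.
\end{enumerate}
\end{theorem}

\pf
If $\tau>\tau_0$, let $f$ be a $\tau$-potential and take $s=\tau$. If $\tau=\tau_0$, let $f$ be the function in Theorem \ref{equivalence} (3) and take $s=0$.

In the first case, we can choose $\kappa$ with $\max(\tau,n-\tau)<\kappa<\tau+2$. Lemma \ref{shell} with $\beta=\tau$ shows that $e^{-(\tau+2)d-\tau f}$ is integrable on $X$. Since $\coth d$ is locally integrable,
\begin{equation}\label{finite}
\int_Xe^{-\tau a}(\coth d-1)<\infty\qquad\text{if }\tau>\tau_0 .
\end{equation}

We prove (1). It suffices to consider large $R$. Let $\rho$ be given by Lemma \ref{gap}, put $L=2\rho+1$, and define
$$
U_R=\{|a-R|\le L,\ |\psi-R|\le L\}.
$$
If $R\le d(p,\sigma p)\le R+1$, then $B_\rho(\sigma p)\subset U_R$, because $|f|\le\rho$ on this ball. Each point of $X$ lies in at most $N(2\rho)$ of the balls $B_\rho(\sigma p)$. By Lemma \ref{gap},
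$$
N(R+1)-N(R)\le C\int_{U_R}|\nabla\psi|^2 .
$$
It remains to bound this integral by $Ce^{\tau R}$. We choose $\zeta$ with $|\zeta'|\ge\frac1{4L}$ on $[R-L,R+L]$.

If $\tau>\tau_0$, we take $\eta$ non-increasing and equal to $1$ on $(-\infty,R+L]$. The bound then follows from \eqref{energy} and \eqref{finite}.

If $\tau=\tau_0$, then $w\equiv0$. So we may take $\eta$ equal to $1$ on $[R-L,R+L]$ and supported in $[R-L-1,R+L+1]$. Let $S_R=\{|a-R|\le L+1\}$. On this set, $d\ge\frac a2\ge\frac{R-L-1}{2}$, and \eqref{energy} gives
$$
\int_{U_R}|\nabla\psi|^2\le C\int_{S_R}e^{-2d}.
$$
We apply Lemma \ref{shell} with $\kappa=\frac{n+1}{2}$ and $\beta=\frac{n-1}{2}$. Since $\kappa d+\beta f=d+\beta a$, the set $S_R\cap\{k\le d\le k+1\}$ has volume at most $Ce^{k+\beta R}$. Summing over the integers $k\ge\frac{R-L-3}{2}$, we obtain
$$
\int_{S_R}e^{-2d}\le Ce^{\beta R}\sum_ke^{-k}\le Ce^{(\beta-\frac12)R}=Ce^{\tau_0R}.
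$$
This proves (1).

We prove (2). Letting $\eta$ and $\zeta$ increase to $1$ in \eqref{energy} and using \eqref{finite}, we find $\int_Xe^{-\tau a}d\nu<\infty$. So, for every $\rho>0$,
$$
\sum_{\sigma\in\Gamma}e^{-\tau d(p,\sigma p)}\,\nu\big(B_\rho(\sigma p)\big)<\infty .
$$
Since the series without the factors $\nu(B_\rho(\sigma p))$ diverges, there are $\sigma_j\in\Gamma$ with $d(p,\sigma_jp)\to\infty$ and $\nu(B_j(\sigma_jp))\to0$. A subsequence of $d\circ\sigma_j-d(p,\sigma_jp)$ converges to a horofunction $b$ with $\Delta b=n$. By Lemma \ref{splitting}, $M$ is a cusp or is hyperbolic. The first possibility is excluded by Example \ref{cusps}, since $\tau>\tau_0$.
\qed

\begin{remark}
The integral \eqref{finite} need not converge when $\tau=\tau_0$, and we do not know a version of (2) at this value for arbitrary complete manifolds. In the next section, we obtain one for ALH manifolds by working on the boundary at infinity.
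\end{remark}

\section{The critical exponent of an ALH manifold and the Yamabe type of its conformal infinity}

In this section, $(M,g)$ is conformally compact of order $C^{m,\alpha}$, with $m\ge3$ and $0<\alpha<1$, and it satisfies \eqref{ALH}. Fix a metric $\gamma$ in the conformal infinity. Let $r$ be its geodesic defining function, and put $\overline g=r^2g$ and $t=-\log r$. By \cite[Lemma 1, Proposition 2 and its proof]{HMR}, both $r$ and $\overline g$ are of class $C^{2,\alpha}$ up to the boundary, and in a collar $\{t\ge t_0\}$ we have
\begin{equation}\label{collar}
|\nabla t|=1,\qquad|\nabla^2t-(g-dt^2)|_g\le Cr\le\tfrac12,\qquad\Delta t=n+qr^2+o(r^2),
\end{equation}
where $q=\frac{R_\gamma}{2(n-1)}$. The flow of $\partial_r=\overline\nabla r$ identifies the collar with a product. There, $\overline g=dr^2+g_r$, and $g_r\to\gamma$ uniformly as $r\to0$.

We lift all these objects to the universal cover of $\overline M$, and we denote its boundary by $\Sigma$. Let $X_0\subset X$ be the complement of $\{t>t_0\}$, and take $p\in X_0$. The group $\Gamma$ acts cocompactly on $X_0$ and on $\Sigma$.

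Consider a unit speed geodesic starting in $X_0$. If it enters the collar, it does so with $\dot t\ge0$. From then on, \eqref{collar} gives
$$
\ddot t\ge(1-Ce^{-t})(1-\dot t^2)\ge\tfrac12(1-\dot t^2).
$$
Consequently, the geodesic never returns to $X_0$, and its part in the collar has $\overline g$-length bounded by a fixed constant. Integrating $\frac{d}{du}(1-\dot t^2)\le-2(1-Ce^{-t})\,\dot t\,(1-\dot t^2)$, where $u$ is the arc length, we also get
\begin{equation}\label{clairaut}
0\le1-\dot t\le1-\dot t^2\le Cr^2 .
\end{equation}

\begin{lemma}\label{divergence}
If $\delta>0$, then $\sum_{\sigma\in\Gamma}e^{-\delta d(p,\sigma p)}=\infty$.
\end{lemma}

\pf
A minimizing geodesic from $p$ to $\sigma p$ stays in $X_0$, and hence within a fixed distance $\rho$ of the orbit. Cutting it in two gives $N(R+S)\le N(R+\rho)N(S+\rho)$. So the function $R\mapsto N(R+2\rho)$ is submultiplicative, which implies $N(R+2\rho)\ge e^{\delta R}$. The series equals $\delta\int_0^\infty N(R)e^{-\delta R}dR$, and therefore it diverges.
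\qed

In the collar, we now put $\psi=d-t$. By \eqref{clairaut},
$$
|\nabla\psi|^2=-2\langle\nabla\psi,\nabla t\rangle\le Cr^2 .
$$
So $\psi$ is Lipschitz for $\overline g$, and $0\le\partial_r\psi\le Cr$. Its boundary value $\psi_0$ satisfies
\begin{equation}\label{trace}
|\nabla\psi_0|_\gamma\le C,\qquad0\le\psi(r,y)-\psi_0(y)\le Cr^2,
\end{equation}
with constants independent of $p\in X_0$. It follows that $\psi_0(\sigma y)=d(p,\sigma p)+O(1)$ for $y$ in any compact subset of $\Sigma$. In particular, $\psi_0$ is proper and bounded from below.

The next inequality is a form of one that goes back to \cite{DJ,LQS}. We prove it in the weak sense that we need.

\begin{proposition}\label{boundary}
Let $n\ge3$ and $u_0=e^{-\tau_0\psi_0}$. The distribution
$$
\mu=\Delta_\gamma u_0-\tau_0\,q\,u_0+2n\tau_0\,e^{-2\psi_0}u_0
$$
is a non-negative measure on $\Sigma$. If $q\ge0$ and $\delta<\tau_0+2$, then
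$$
\mu(\Sigma)+\tau_0\int_\Sigma q\,u_0<\infty .
$$
\end{proposition}

\pf
Let $u=e^{-\tau_0\psi}$. Since $r^{n-2}=e^{-2\tau_0t}$ and $|\nabla\psi|^2=-2\langle\nabla\psi,\nabla t\rangle$, we have
$$
\dv(r^{n-2}\nabla u)=-\tau_0\,r^{n-2}u\,\Delta\psi\ge\tau_0\,r^nu\,\big(q-2ne^{-2\psi}+o(1)\big).
$$
Here we have used \eqref{collar} and $\Delta d\le n\coth d$.

Let $\theta\ge0$ be a test function on $\Sigma$. Let $\eta_T(t)$ be equal to $1$ on $[T,2T]$, equal to $0$ outside $[T-1,2T+1]$, and linear in between. We test with $\theta\eta_T$. As $r^ndv_g=dt\,dv_{g_r}$ and $\partial_ru=O(r)$, the term containing $\eta_T'$ is bounded, and we get
$$
-\int\!\!\int\eta_T\langle\nabla u,\nabla\theta\rangle_{g_r}\,dv_{g_r}dt
\ge\tau_0\int\!\!\int\eta_T\,\theta u\,(q-2ne^{-2\psi})\,dv_{g_r}dt-o(T).
$$
By \eqref{trace}, $u(r,\cdot)\to u_0$ uniformly on the support of $\theta$. The gradients are bounded there, so they converge weakly. Dividing by $T$ and letting $T\to\infty$ gives $\mu\ge0$.

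Next, let $\zeta$ be a non-increasing $C^1$ function with values in $[0,1]$, vanishing near $+\infty$. The function $\zeta(\psi_0)$ has compact support, and $\langle\nabla\zeta(\psi_0),\nabla u_0\rangle\ge0$. Hence
$$
\int_\Sigma\zeta(\psi_0)\,d\mu+\tau_0\int_\Sigma\zeta(\psi_0)\,q\,u_0\le2n\tau_0\int_\Sigma e^{-(\tau_0+2)\psi_0}.
$$
The last integral is at most $C\sum_\sigma e^{-(\tau_0+2)d(p,\sigma p)}$, which is finite if $\delta<\tau_0+2$. We let $\zeta$ increase to $1$.
\qed

\begin{theorem}\label{rigidity}
Let $(M,g)$ be an $(n+1)$-dimensional conformally compact manifold of order $C^{m,\alpha}$, with $m\ge3$ and $0<\alpha<1$, satisfying \eqref{ALH}.
\begin{enumerate}
\item If $n\ge3$ and $\Y(\partial M,[\gamma])\ge0$, then $\delta\le\frac{n-2}{2}$. Equality holds if and only if $M$ is hyperbolic and $\Y(\partial M,[\gamma])=0$.
\item If $\delta\ge\frac n2$, then $\lambda_0(M)\le\delta(n-\delta)$. Equality holds if and only if $M$ is hyperbolic.
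\end{enumerate}
\end{theorem}

\pf
If $M$ is a cusp, it is the hyperbolic space by Example \ref{cusps}, and both statements are clear. So we assume that it is not. Theorem \ref{main} then gives $\delta\le\tau$.

If $\delta\ge\frac n2$, Proposition \ref{spectrum} yields $\lambda_0(M)=\tau(n-\tau)\le\delta(n-\delta)$, with equality exactly when $\tau=\delta$. In that case, $M$ is hyperbolic by Lemma \ref{divergence} and Theorem \ref{main} (2). The converse follows from Example \ref{hyperbolic}. This proves (2).

Suppose now that $\Y(\partial M,[\gamma])\ge0$. By \cite[Theorems 5 and 6]{HMR}, $\partial M$ is connected and $\Ch(M,g)=n$. So $\delta\le\tau=\tau_0$. For hyperbolic manifolds with vanishing Yamabe invariant, $\delta=\tau_0$ by \cite{N}. Conversely, assume that $\delta=\tau_0>0$, and choose $\gamma$ so that either $q>0$ or $q\equiv0$. By Lemma \ref{divergence}, $\int_\Sigma u_0=\infty$. Proposition \ref{boundary} then shows that $q\equiv0$, that is, $\Y(\partial M,[\gamma])=0$, and that $\mu(\Sigma)<\infty$. It remains to prove that $M$ is hyperbolic.

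\smallskip
{\em Step 1: a horofunction with harmonic boundary value.}
For each compact set $K\subset\Sigma$, the series $\sum_\sigma\mu(\sigma K)$ converges, whereas $\sum_\sigma e^{-\tau_0d(p,\sigma p)}$ diverges. So there are $\sigma_j\in\Gamma$, with $R_j=d(p,\sigma_jp)\to\infty$, such that $e^{\tau_0R_j}\mu(\sigma_jK)\to0$ for every compact $K$.

Passing to a subsequence, $d\circ\sigma_j-R_j$ converges to a horofunction $b$, and $\psi_0\circ\sigma_j-R_j$ converges locally uniformly to a function $\psi_\infty$. By \eqref{trace},
\begin{equation}\label{traceb}
|\nabla\psi_\infty|_\gamma\le C,\qquad0\le b-t-\psi_\infty\le Cr^2 .
\end{equation}
Pull back the identity defining $\mu$ by $\sigma_j$, and multiply it by $e^{\tau_0R_j}$. The left side and the last term both tend to zero. Hence $u_\infty=e^{-\tau_0\psi_\infty}$ is harmonic on $(\Sigma,\gamma)$.

Fix $y\in\Sigma$, and let $z_k$ be the point $(r,y)=(\frac1k,y)$. Taking limits of minimizing geodesics from $\sigma_j^{-1}p$ to $z_k$, we find points $x_k\in\{t=t_0\}$ with
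\begin{equation}\label{calibrated}
b(z_k)-b(x_k)=d(x_k,z_k).
\end{equation}
The bound on the $\overline g$-length keeps the $x_k$ in a compact set, so we may assume that $x_k\to x_0$.

\smallskip
{\em Step 2: barriers near infinity.}
For $\varepsilon>0$, let $\varphi=-\tau_0^{-1}\log(u_\infty+\varepsilon)$. This function is bounded from above, and it satisfies
$$
\varphi\le\psi_\infty,\qquad\Delta_\gamma\varphi=\tau_0|\nabla\varphi|_\gamma^2 .
$$
By \eqref{traceb} and the Schauder estimates, its first and second derivatives are bounded and uniformly H\"older continuous. We extend $\varphi$ to the collar, keeping these properties for $\overline g$, so that $\partial_r\varphi=0$ along $\Sigma$.

Let $G=t+\varphi$. Write $Q=|\nabla\varphi|^2_\gamma$ and $S=\overline\nabla^2\varphi(\partial_r,\partial_r)$, both evaluated on $\Sigma$. We use \eqref{collar}, the expansion $\partial_r\varphi=rS+o(r)$, and the conformal change formula
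$$
\nabla^2\varphi=\overline\nabla^2\varphi+r^{-1}\big(dr\otimes d\varphi+d\varphi\otimes dr-\partial_r\varphi\,\overline g\big).
$$
Up to errors which are $o(r^2)$ uniformly on $\Sigma$, they give
\begin{align*}
|\nabla G|^2&=1+r^2(Q-2S),\\
\Delta G&=n+r^2\big(\Delta_\gamma\varphi-(n-2)S\big),\\
\nabla^2G(\nabla G,\nabla G)&=-r^2(Q-2S).
\end{align*}
Therefore
$$
\dv\frac{\nabla G}{|\nabla G|}=n+r^2(\Delta_\gamma\varphi-\tau_0Q)+o(r^2)=n+o(r^2).
$$

Put $T_k=G(z_k)$, which tends to infinity, and $F_k=\{G\ge T_k\}$. Since $\varphi$ is bounded from above, $r\le Ce^{-T_k}$ on $F_k$. So, for large $k$, the set $F_k$ is a closed $C^2$ domain of $X$ with mean curvature at most $-n+o(e^{-2T_k})$. By \eqref{comparison},
\begin{equation}\label{almost}
\Delta d_{F_k}\le n\tanh(d_{F_k}+c_k),\qquad\text{where }T_k+c_k\to-\infty .
\end{equation}

\smallskip
{\em Step 3: the maximum principle.}
Let $f_k=T_k-d_{F_k}$. On $F_k$, \eqref{traceb} and $\varphi\le\psi_\infty$ give $b\ge T_k-o(1)$. As $b$ is $1$-Lipschitz, $f_k\le b+o(1)$ on $X$. On the other hand, \eqref{calibrated} gives
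$$
f_k(x_k)\ge T_k-d(x_k,z_k)=b(x_k)+G(z_k)-b(z_k).
$$
So the $f_k$ subconverge to a $1$-Lipschitz function $f^\varepsilon$ with
$$
f^\varepsilon\le b,\qquad f^\varepsilon(x_0)\ge b(x_0)+\varphi(y)-\psi_\infty(y).
$$
Since $d_{F_k}=T_k+O(1)$ on compact sets, \eqref{almost} shows that $\Delta f^\varepsilon\ge n$.

Letting $\varepsilon\to0$, we obtain a function $f\le b$ with $f(x_0)=b(x_0)$ and $\Delta f\ge n\ge\Delta b$. The strong maximum principle gives $f=b$, so $\Delta b=n$. By Lemma \ref{splitting}, $M$ is hyperbolic.
\qed

\section{Some direct consequences}

\subsection{Kleinian groups}
For geometrically finite groups without cusps, the linear isoperimetric inequality was characterized in \cite[Corollary 8]{HMR} by means of \cite{SY}. We can now treat all torsion-free discrete groups, finitely generated or not.

\begin{corollary}\label{kleinian}
Let $M=\Hy^{n+1}/\Gamma$ be a complete hyperbolic manifold with $n\ge2$. The inequality $A(\partial\Omega)\ge nV(\Omega)$ holds for all smooth compact domains $\Omega\subset M$ if and only if $\delta\le\frac{n-2}{2}$ or $\Gamma$ preserves a horosphere.
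\end{corollary}

\pf
The manifold $M$ is a cusp exactly when $\Gamma$ preserves a horosphere, and then $\Ch(M,g)=n$. Otherwise, Example \ref{hyperbolic} and Theorem \ref{main} give $\tau=\max(\delta,\tau_0)$. We conclude by Theorem \ref{equivalence}.
\qed

\subsection{Three-dimensional manifolds}
When $n=2$, Theorem \ref{main} says that orbits grow at most linearly. This determines the homotopy type.

\begin{corollary}\label{three}
Let $(M,g)$ be a complete three-manifold with $\Ric_g+2g\ge0$ and $\Ch(M,g)=2$. Then $M$ is a cusp, or it is homotopy equivalent to a point or to a circle.
\end{corollary}

\pf
Assume that $M$ is not a cusp. We first show that $X$ has one end, by a splitting argument in the spirit of \cite{CG,LW}. The function of Theorem \ref{equivalence} (3) lifts to $X$, so $X$ also has Cheeger constant $2$. Let $F_j\subset X$ be the sets of Proposition \ref{barriers} for an exhaustion of $X$.

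Suppose that the complement of a smooth compact domain $K$ has at least two unbounded components. One of them, say $E_1$, meets infinitely many $F_j$. Let $E_2$ be another one. Let $f$ be a normalized limit of $-d_{F_j\cap E_1}$, and let $b$ be a horofunction defined by points of $E_2$. Then $\Delta f\ge2\ge\Delta b$.

If $x\notin E_1$, minimizing geodesics from $x$ to $F_j\cap E_1$ cross $K$. So there is $y\in K$ with $f(y)=f(x)+d(x,y)$. Likewise, if $x\notin E_2$, there is $y\in K$ with $b(y)=b(x)-d(x,y)$. In both cases, $(b-f)(y)\le(b-f)(x)$. The superharmonic function $b-f$ therefore attains its minimum, and it is constant. Thus $\Delta b=2$. By Lemma \ref{splitting}, $X$ is the hyperbolic space, which has only one end. This is a contradiction.

Since $X$ is simply connected and has one end, $H_2(X)\cong H^1_c(X)=0$. As $X$ is also non-compact, it is contractible, and $\Gamma$ is torsion-free. Suppose that $\Gamma$ contains an element $\sigma\ne1$, and put $\ell=d(p,\sigma p)$. Each coset of $\langle\sigma\rangle$ contributes at least $2R/\ell-O(1)$ to $N(R)$. Since $N(R)\le C(1+R)$ by Theorem \ref{main}, there are only finitely many cosets. A torsion-free group with an infinite cyclic subgroup of finite index is infinite cyclic.
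\qed

\subsection{Incompressible submanifolds}
The bound on $\delta$ also restricts the closed submanifolds which carry part of the fundamental group.

\begin{corollary}
Suppose that $n\ge3$, $\Ric_g+ng\ge0$, $\Ch(M,g)=n$, and that $M$ is not a cusp. Let $W$ be a closed connected manifold of dimension $k\ge3$, immersed in $M$ so that $\pi_1(W)\to\pi_1(M)$ is injective. Then the induced metric has volume entropy at most $\frac{n-2}{2}$. If $W$ admits a hyperbolic metric $g_0$, then
$$
{\rm Vol}(W,g)\ge\Big(\frac{2k-2}{n-2}\Big)^k\,{\rm Vol}(W,g_0).
$$
\end{corollary}

\pf
The lifted immersion does not increase distances, so the volume entropy $h$ of $W$ is at most $\delta\le\tau_0$. The second assertion follows from the inequality $h^k\,{\rm Vol}(W,g)\ge(k-1)^k\,{\rm Vol}(W,g_0)$ of \cite{BCG}.
\qed

For $n=2k$, equality holds for the convex cores of the manifolds at the end of Example \ref{hyperbolic}. The corollary applies to every PE manifold in the class \eqref{ALH} whose conformal infinity has non-negative Yamabe invariant.

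\subsection{The bottom of the spectrum}
Finally, Proposition \ref{spectrum} and Theorem \ref{main} give a version of Theorem \ref{rigidity} (2) with no hypothesis at infinity.

\begin{corollary}
Let $(M,g)$ be a complete $(n+1)$-dimensional manifold with $n\ge2$ and $\Ric_g+ng\ge0$. Suppose that $M$ is not a cusp and that $\delta\ge\frac n2$. Then
$$
\lambda_0(M)\le\delta(n-\delta).
$$
If equality holds and $\sum_{\sigma\in\Gamma}e^{-\delta d(p,\sigma p)}=\infty$, then $M$ is hyperbolic.
\end{corollary}

\begin{remark}
If $M$ is closed, then $\lambda_0(M)=0$, and the series diverges by the argument of Lemma \ref{divergence}. The corollary then reduces to the theorem of \cite{LeW} that a closed manifold with $\Ric_g\ge-ng$ and volume entropy $n$ is hyperbolic. In this case, our argument is close to that of \cite{Liu}.
\end{remark}

\end{document}
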